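\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{definition}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[The Kato--Kuzumaki Conjecture for Higher Local Fields]
{The Kato--Kuzumaki Conjecture for Henselian Higher Local Fields of
Mixed Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an $N$-dimensional henselian local field of mixed characteristic
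whose first residue field has transcendence degree $N-1$ over $\F_p$. It is
proved that $K$ has the property $C_i^q$ of Kato and Kuzumaki if and only if
$i+q\geq N+1$. For complete higher local fields of mixed characteristic,
$C_i^q$ is proved in this range away from $p$.
\end{abstract}
\maketitle

\section*{Introduction}

We fix a prime $p$ (possibly $p=2$), an integer $N\geq1$ and an algebraic
closure $k$ of $\F_p$. Milnor $K$-groups are denoted by $K_q$. A valued field
$L$ has valuation ring $O_L$ and henselization $L^h$. The value of a tuple is
the least value of its entries.

Let $K$ be a henselian valued field of characteristic $0$ with finite residue
field of characteristic $p$. Assume that its valuation $v$ has value group
$\Z^N$, ordered lexicographically, and that the first coordinate of $v(p)$ is
positive. The first coordinate of $v$ is a discrete valuation; we assume that
its residue field $K^{(1)}$ has degree $p^{N-1}$ over its subfield of $p$-th
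powers. Such a $K$ is called an \emph{$N$-dimensional henselian local field of
mixed characteristic}. There are two main families, both stable under finite
extensions.

$\bullet$ The usual, complete, $N$-dimensional local fields of mixed
characteristic, such as $\Q_p\{\!\{t_2\}\!\}\dots\{\!\{t_N\}\!\}$.

$\bullet$ The fields of \emph{algebraic type}, for which $K^{(1)}$ has
transcendence degree $N-1$ over $\F_p$. These include the henselization of the
function field of an $N$-dimensional arithmetic scheme along a Parshin chain
whose divisor lies over $p$, and the $p$-adic completion of this henselization.

For a variety $Z$ over a field $L$, let $N_q(Z)\subset K_q(L)$ be the subgroup
generated by the norms from all finite extensions $L'/L$ with
$Z(L')\neq\emptyset$.

\begin{definition}
A field is $C_i^q$ if $N_q(Z)=K_q(L)$ for each of its finite extensions $L$ and
each projective hypersurface $Z$ over $L$ given by a form of degree $d$ in more
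than $d^i$ variables.
\end{definition}

Kato and Kuzumaki \cite{KK} conjectured that a field of characteristic $0$ is
$C_i^q$ exactly when its cohomological dimension is at most $i+q$. The field $K$
has cohomological dimension $N+1$. Our results are the following.

\begin{Thm}\label{T1}
Suppose $K$ is of algebraic type. Then $K$ is $C_i^q$ if and only if
$i+q\geq N+1$.
\end{Thm}

\begin{Thm}\label{T2}
Let $K$ be any $N$-dimensional henselian local field of mixed characteristic,
for instance a complete one. Let $i+q\geq N+1$ and let $Z$ be given by a form
over $K$ of degree $d$ in more than $d^i$ variables. Then $K_q(K)/N_q(Z)$ is
killed by the $p$-part of $d$, and it vanishes if $q\geq N$.
\end{Thm}

For complete $K$ with $N\geq2$ and $q<N$, we do not prove that the remaining
$p$-group vanishes.

The conjecture fails for certain fields built by transfinite induction
\cite{Me,CM}, and it is regarded as open for the fields of arithmetic. The case
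$i=0$ follows from the norm residue theorem. Wittenberg \cite{Wi} proved $C_1^1$
for $p$-adic fields, and Izquierdo \cite{Iz} proved the conjecture for complex
function fields. Function fields of $p$-adic curves are $C_2^2$ by \cite{IL}.
The closest work is that of Gambardella and Kartas \cite{GK}. They prove the
conjecture for several henselian fields of equal characteristic, among them the
perfection of $\F_p((t_1))\dots((t_N))$, and they prove $C_1^N$ for
$\Q_p((t_2))\dots((t_N))$. To our knowledge the conjecture was not known for any
field covered by Theorem~\ref{T1}. The extreme cases $q=0$ and $q=N$ are
included here. The core of the paper is the intermediate range $0<q<N$, in which
both the degree bound and the norms matter.

As in \cite{GK}, we show that a given symbol is a norm from fields in a deeply
ramified tower, and we replace resolution of singularities by Kuhlmann's theory
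of tame fields \cite{Ku2}. Two further steps are needed in mixed characteristic.
The first is to solve equations in Witt vectors over a tame field of
characteristic $p$. For this we construct a Galois-invariant valuation, a method
that goes back to Koll\'ar's work on Ax's conjecture \cite{Ko}. We measure
valuations by codimensions of contact loci, as in \cite{ELM}, and prove that
this measure is convex by letting two jets collide, in the manner of \cite{Hi}.
Convexity arguments for valuations in characteristic $0$ appear in \cite{XZ}. The
second step carries the solution and the norm relation to characteristic $0$. It
is a finite-level form of the field-of-norms construction \cite{De,Sch}, and
uses a map on $K$-groups modelled on that of Abrashkin and Jenni
\cite[Subsection 4.2]{AJ}.

Section~\ref{S1} collects facts on valued fields and norms. The invariant
valuation is constructed in Section~\ref{S2} and turned into a solution in
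Section~\ref{S3}. Section~\ref{S4} treats the passage to characteristic $0$, and
Section~\ref{S5} contains the proofs of both theorems.

\section{Preliminaries}\label{S1}

\subsection{Tame fields}

A henselian field is \emph{defectless} if the degree of each finite extension is
the product of its ramification index and residue degree. It is \emph{tame} if,
moreover, the ramification indices are prime to $p$ and the residue extensions
are separable. We use three results of Kuhlmann.

(T1) If $L$ is defectless and the values of $u_1,\dots,u_q$ are rationally
independent over $vL$, then $L(u_1,\dots,u_q)^h$ is defectless
\cite[Theorem 1.1]{Ku1}.

(T2) A tame field is existentially closed in a valued extension as soon as its
value group and residue field are existentially closed in those of the
extension. An extension of tame fields with equal value groups and equal residue
fields is elementary \cite[Theorem 1.4]{Ku2}.

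(T3) Let $L_0$ be algebraically closed in a tame field $L$, with algebraic
residue extension. Then $L_0$ is tame, $vL/vL_0$ is torsion free, and the
residue fields coincide \cite[Lemma 3.7]{Ku2}.

\begin{definition}
A nontrivially valued henselian field $\Sigma$ is \emph{residual} if its residue
field is an infinite subfield of $k$ and all its algebraic extensions are
unramified.
\end{definition}

\begin{Lem}\label{Lec}
A residual field $\Sigma$ is existentially closed in every valued extension
$\Phi$ such that the residue field of $\Sigma$ is algebraically closed in that
of $\Phi$.
\end{Lem}

\begin{proof}
The field $\Sigma$ is tame. Its value group is divisible and nonzero, hence
existentially closed in every ordered extension. Its residue field is pseudo
algebraically closed by the Lang--Weil estimate, hence existentially closed in
every regular extension. Apply (T2).
\end{proof}

\subsection{Approximate zeros}

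We need a uniform version of Greenberg's theorem \cite{Gr}.

\begin{Lem}\label{Lapp}
Let $B$ be a henselian field of characteristic $0$ in whose value group the
multiples of $v(p)$ are cofinal. Let $F$ be a finite system of forms of degree
$D$ over $B$. There is an integer $c\geq1$ with the following property. If $L/B$
is finite and $v(F(x))\geq Dv(x)+c\,v(p)$ for some nonzero vector $x$ over $L$,
then $F$ has a nontrivial zero in $L$.
\end{Lem}

\begin{proof}
Otherwise choose counterexamples $(L_c,x_c)$ with $v(x_c)=0$, and let $(L,x)$ be
a nonprincipal ultraproduct of them. The valuation ring $O_L[1/p]$ is henselian
and contains $B$. The reduction of $x$ is a nontrivial zero of $F$ in its residue
field. This field has characteristic $0$, so it embeds in $L$ over $B$. Thus $F$
has a nontrivial zero in $L$, hence in some $L_c$, a contradiction.
\end{proof}

\subsection{Galois cohomology and norms}\label{S1.3}

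Fix a prime $\ell$ and $q\geq0$, and put $H^j(L)=H^j(L,\Z/\ell(q))$. The
coefficients are $\mu_\ell^{\otimes q}$ if $\ell\neq\operatorname{char}L$, and
$\Omega^q_{\log}[-q]$ otherwise. Then $H^q(L)=K_q(L)/\ell$, and corestriction is
the norm \cite{BK,Vo}. If $L$ is henselian with finite residue field, $\chi_0$
denotes an unramified character of order $\ell$.

\begin{Lem}\label{Ltop}
Let $E$ be a henselian field of characteristic $p=\ell$ with finite residue
field $\kappa$, lexicographic value group $\Z^q$, and $[E:E^p]=p^q$. Let the
values of $u_1,\dots,u_q$ form a basis of $\Z^q$. Then $H^{q+1}(E)$ has order $p$
and is generated by $\chi_0\cup\{u_1,\dots,u_q\}$.
\end{Lem}

\begin{proof}
Every $y\in E$ is uniquely a sum $\sum y_a^pu^a$ over $0\leq a_j<p$, and the
nonzero terms have distinct values. Put $\cC y=y_0$. This is the Cartier
operator in the basis $d\log u_1\wedge\dots\wedge d\log u_q$, so
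$H^{q+1}(E)=E/(1-\cC)E$. We have $v(\cC y)\geq v(y)/p$. Looking at one coordinate
of the value at a time, we see that some iterate $\cC^jy$ is integral. The maximal
ideal lies in $(1-\cC)E$, because $(1-\cC)y^p=y^p-y$. Finally, if $v(y)<0$ then
$v((1-\cC)y)<0$. Hence $H^{q+1}(E)=\kappa/(1-\cC)\kappa\simeq\Z/p$.
\end{proof}

For the field $K$, for $q=N$ and any $\ell$, it follows that
\begin{equation}\label{Etop}
\operatorname{cd}_\ell K=N+1,\qquad
H^{N+1}(K)=\langle\chi_0\cup\{\pi_1,\dots,\pi_N\}\rangle\simeq\Z/\ell ,
\end{equation}
where the values of the $\pi_j$ are the standard basis of $\Z^N$. For
$\ell\neq p$ one takes residues $N$ times. For $\ell=p$ one applies
Lemma~\ref{Ltop} to $K^{(1)}$, together with Kato's theorem
\cite[Theorem 3 and Corollary]{Ka}. That theorem gives $\operatorname{cd}_pK=N+1$
and an isomorphism $H^N(K^{(1)},\Z/p(N-1))\simeq H^{N+1}(K,\Z/p(N))$, obtained by
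lifting and multiplying by $\pi_1$.

Now let $L$ be either a field as in Lemma~\ref{Ltop}, with $\ell=p$, or the
field $K$, with $q=N$. Let $P$ be a Sylow $\ell$-subgroup of
$\Gal(L^{\rm sep}/L)$ and $L^{(\ell)}$ its fixed field. If $\varphi\in P$ and
$\chi_0(\varphi)\neq0$, then $\varphi$ topologically generates a group $\Z_\ell$
meeting inertia trivially. So the perfect closure $\Sigma_\varphi$ of the fixed
field of $\varphi$ is residual. The use of these fields in the next lemma follows
Neukirch's approach to class field theory \cite{Ne}.

\begin{Lem}\label{Ltower}
Let $\alpha\in K_q(L)/\ell$ satisfy $\chi_0\cup\alpha\neq0$. Let $\cU$ be a set of
finite separable extensions of $L^{(\ell)}$ such that every $\varphi\in P$ with
$\chi_0(\varphi)\neq0$ fixes a member of $\cU$. Then there are cyclic extensions
$L^{(\ell)}=L_1\subset\dots\subset L_m$, each of degree $\ell$ over the preceding
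one, and elements $\alpha_j\in K_q(L_j)/\ell$, such that:

{\rm a)} $\alpha_1$ is the image of $\alpha$, and
$N_{L_{j+1}/L_j}\alpha_{j+1}=\alpha_j$;

{\rm b)} $\chi_0$ is nontrivial on $L_m$, and $L_m$ contains a member of $\cU$.
\end{Lem}

\begin{proof}
By passage to the limit, every finite separable extension of $L^{(\ell)}$ has
$|H^{q+1}|\leq\ell$ and $H^{q+2}=0$. By compactness there is a finite Galois
extension $L'/L^{(\ell)}$, splitting $\chi_0$, such that every $\varphi$ with
$\chi_0(\varphi)\neq0$ fixes a member of $\cU$ contained in $L'$.

Suppose $L_j\subset L'$ and $\alpha_j$ have been found with
$\chi_0\cup\alpha_j\neq0$; this holds for $j=1$. If $\Gal(L'/L_j)$ is cyclic,
then $\chi_0$ is nonzero on a generator and we stop. Otherwise this group has a
character $\chi$ of order $\ell$ independent of $\chi_0$. After subtracting a
multiple of $\chi_0$ we have $\chi\cup\alpha_j=0$. Let $L_{j+1}$ be the field cut
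out by $\chi$, and $I$ the augmentation ideal of $\F_\ell[\Gal(L_{j+1}/L_j)]$.

The obstruction to $\alpha_j$ being a norm from $L_{j+1}$ lies in
$H^{q+1}(L_j,I(q))$. Its image in $H^{q+1}(L_j,(I/I^2)(q))=H^{q+1}(L_j)$ is a
multiple of $\chi\cup\alpha_j$, so is zero. The functor $H^{q+1}$ is right exact,
and $I$ is a quotient of the group ring. Hence there are surjections
$$H^{q+1}(L_{j+1})\to H^{q+1}(L_j,I(q))\to H^{q+1}(L_j).$$
The first group has order at most $\ell$ and the last is nonzero, so both maps
are bijective. Thus $\alpha_j=N\alpha_{j+1}$ for some $\alpha_{j+1}$. By the
projection formula $\chi_0\cup\alpha_{j+1}\neq0$, and we continue.
\end{proof}

\section{Invariant valuations in characteristic $p$}\label{S2}

Valuations on rings may take the value $\infty$. For such a valuation $\nu$ and a
Witt vector $y=(y_0,y_1,\dots)$ put
$$\nu_J(y)=\min_{j<J}p^{-j}\nu(y_j).$$

Let $q\geq0$ and let $R\subset k[[u_1,\dots,u_q]]$ be the henselization of
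$k[u_1,\dots,u_q]$ at the origin. Let a profinite group $G$ act on $R$ with open
stabilizers, so that $\sigma k=k$ and $\sigma u_j\in u_jR^*$ for $\sigma\in G$. Fix
$a\in\Z_{>0}^q$, and let $w_a$ be the monomial valuation with $w_a(u_j)=a_j$.

Fix $n,M\geq1$. Let $S=R[X_{ij}]$, where $1\leq i\leq n$ and $0\leq j<M$, graded by
$\deg X_{ij}=p^j$. The variables form a vector $X\in W_M(S)^n$. Let $\cH$ be the set
of nonzero homogeneous elements of $S$. The group $G$ acts on $S$ through the
coefficients.

\subsection{Jets}

Let $\Omega$ be an algebraically closed field of infinite transcendence degree
over $k$, and let $\ord$ be the $z$-adic valuation of $\Omega[[z]]$. Put
$A=W_M(\Omega)[[z]]$. Define a continuous homomorphism of $W_M(\Omega)$-algebras
$$\iota:A\to W_M(\Omega[[z]]),\qquad 1+z\mapsto[1+z].$$
Negative powers of $z$ are read as $1$ in the next statement.

\begin{Lem}\label{Ljet}
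If $y\in z^bA$, then $\ord_M\iota(y)\geq b-M$. If $J\leq M$ and
$\ord_J\iota(y)\geq b$, then $y\in p^JA+z^{b-M^2}A$.
\end{Lem}

\begin{proof}
The element $\iota(z)-[z]$ lies in the image of the Verschiebung, so its $M$-th
power is zero. The binomial formula gives the first claim, and also the
convergence of $\iota$.

For the second we show that $y\in p^jA+z^{b-(j-1)M}A$ for $1\leq j\leq J$. This is
clear for $j=1$. Let $j<J$ and $y=y'+p^jy''$ with $y'\in z^{b-(j-1)M}A$. Then
$\ord_J\iota(p^jy'')\geq b-jM$. The $j$-th component of $\iota(p^jy'')$ is
$(y''\bmod p)^{p^j}$. So $y''\in pA+z^{b-jM}A$, as required.
\end{proof}

An \emph{arc of level $m\geq1$} is a homomorphism $\gamma:R\to\Omega[[z]]$ given by
a substitution $u_j\mapsto z^{ma_j}y_j$ with $y_j\in\Omega[[z]]$. It is
\emph{generic} if all the coefficients of the $y_j$ are algebraically independent
over $k$. For $x\in A^n$, the arc $\gamma$ and the rule $X\mapsto\iota(x)$ define a
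homomorphism $S\to\Omega[[z]]$, written $g\mapsto g(\gamma,x)$.

For a finitely supported function $b:\cH\to\Z_{\geq0}$ put
$$V(\gamma,b)=\{x\in A^n\mid \ord g(\gamma,x)\geq b(g)\text{ for all }g\in\cH\}.$$
We regard $(A/z^H)^n$ as an affine space of dimension $nMH$, with the Witt
components of the coefficients as coordinates. By Lemma~\ref{Ljet},
$V(\gamma,b)$ is the preimage of a closed subset of this space for large $H$. So it
has irreducible components and a codimension, which is $\infty$ if the set is empty.

The set $V(\gamma,b)$ is a cone: it is stable under multiplication by
Teichm\"uller elements, which act with positive weights. Hence all its components
contain $0$. In a closed family of cones the dimension of the fibre is upper
semicontinuous. Our family is defined over $k$ and involves finitely many
coefficients of the $y_j$. Therefore the codimension is largest for generic
$\gamma$. We denote this largest value by $c_m(b)$; it does not depend on $\Omega$.

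\subsection{Collision of two jets}

\begin{Lem}\label{Lcoll}
{\rm a)} $c_m(b\circ\sigma)=c_m(b)$ for $\sigma\in G$.

{\rm b)} $c_{m+m'}(b+b')\leq c_m(b)+c_{m'}(b')$.
\end{Lem}

\begin{proof}
a) Let $\tau$ be an automorphism of $\Omega$ extending $\sigma^{-1}|_k$. If $\gamma$
is an arc of level $m$, so is $\tau\gamma\sigma$. Moreover
$\tau\bigl((\sigma g)(\gamma,x)\bigr)=g(\tau\gamma\sigma,\tau x)$. This gives one
inequality, and the other follows by symmetry.

b) Let $\gamma$ be the arc $u_j\mapsto z^{(m+m')a_j}y_j$. Put
$\Lambda=\Omega[[\varepsilon]]$ and define
$$\gamma_\varepsilon:R\to\Lambda[[z]],\qquad
u_j\mapsto z^{ma_j}(z-\varepsilon)^{m'a_j}y_j .$$
Take $H$ large. Consider the affine space over $\Lambda$ of $n$-tuples $x$ of
polynomials in $z$, of degree $<2H$, with Witt vector coefficients. Impose the
conditions
$$g(\gamma_\varepsilon,x)\equiv0\bmod z^{b(g)}(z-\varepsilon)^{b'(g)},\qquad g\in\cH .$$
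By Weierstrass division they define a closed family of cones over $\Lambda$. Its
special fibre is $V(\gamma,b+b')$ modulo $z^{2H}$.

Let $\Omega'$ be an algebraic closure of $\Omega((\varepsilon))$. Over $\Omega'$ the
conditions split into conditions at $z=0$ and at $z=\varepsilon$. At the second point
use the parameter $z'$ given by $1+z=(1+\varepsilon)(1+z')$. On Witt vector
polynomials use the substitution $1+z=[1+\varepsilon](1+z')$, which is compatible
with $\iota$. The expansions of $\gamma_\varepsilon$ in $z$ and in $z'$ are arcs
$\gamma_0$ and $\gamma_1$ over $\Omega'$, of levels $m$ and $m'$.

The element $[1+\varepsilon]-1$ is a unit of $W_M(\Omega')$. By the Chinese remainder
theorem, $x\mapsto(x\bmod z^H,\;x\bmod z'^H)$ is therefore an isomorphism of affine
spaces. It identifies the geometric generic fibre with the product of
$V(\gamma_0,b)$ and $V(\gamma_1,b')$, both taken at order $H$. This product has
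codimension at most $c_m(b)+c_{m'}(b')$. By semicontinuity so does the special
fibre.
\end{proof}

For finitely supported $b:\cH\to\Q_{\geq0}$ let $c(b)$ be the infimum of
$c_m(mb)/m$ over all $m$ with $mb$ integral. By Lemma~\ref{Lcoll} this is also the
limit over sufficiently divisible $m$. The function $c$ is increasing,
$G$-invariant, and convex for rational convex combinations.

For $\beta:\cH\to[0,\infty]$ write $b\prec\beta$ if $b(g)<\beta(g)$ on the support of
$b$. For real $C\geq0$ put
$$\cK_C=\{\beta\in[0,\infty]^{\cH}\mid c(b)\leq C\text{ for all }b\prec\beta\}.$$
This set is compact and $G$-stable. It is closed under rational convex
combinations, and $\cK_C=\bigcap_{\delta>0}\cK_{C+\delta}$.

\begin{Prop}\label{Pinv}
Let $\beta_0\in\cK_C$ be $G$-invariant. There is a $G$-invariant valuation
$\nu:S\to[0,\infty]$, extending $w_a$, whose restriction to $\cH$ lies in $\cK_C$ and
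is at least $\beta_0$.
\end{Prop}

\begin{proof}
Call a valuation \emph{graded} if it extends $w_a$ and the value of each element is
the least value of its homogeneous parts. The graded valuations form a closed
subset of $[0,\infty]^S$. We first show that each $\beta\in\cK_C$ is dominated by a
graded valuation in $\cK_C$.

Let $b\prec\beta$ and $\delta>0$. Choose $m$ with $c_m(mb)\leq(C+\delta)m$. Choose a
generic arc $\gamma$ of level $m$, and a component $Y$ of $V(\gamma,mb)$ of
codimension $c_m(mb)$. Put
$$\nu(g)=\frac1m\min_{x\in Y}\ord g(\gamma,x).$$
This is a valuation since $Y$ is irreducible. It is graded since $\gamma$ is generic
and $Y$ is a cone. Clearly $\nu\geq b$. If $b'$ is integral, finitely supported and
$b'\leq m\nu$, then $V(\gamma,b')\supset Y$, so $c_m(b')\leq(C+\delta)m$. Hence
$\nu\in\cK_{C+\delta}$. Letting $b$ increase and $\delta$ decrease, we obtain the claim
by compactness.

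By Zorn's lemma choose $\beta\geq\beta_0$ maximal among the $G$-invariant elements of
$\cK_C$. Let $\nu\geq\beta$ be a graded valuation in $\cK_C$, and put
$\bar\nu(g)=\int_G\nu(\sigma g)\,d\sigma$ for $g\in\cH$. On any finite subset of $\cH$
this is an average of finitely many translates of $\nu$. So $\bar\nu\in\cK_C$. It is
invariant and $\bar\nu\geq\beta$, hence $\bar\nu=\beta$. Since
$\nu(\sigma g)\geq\beta(g)$ for all $\sigma$, it follows that $\nu=\beta$ on $\cH$. Thus
$\nu$ is invariant.
\end{proof}

\subsection{Systems of forms}

Let $F$ be a system of $r$ forms of degree $D\geq2$ in $n$ variables over
$\Z[t_1,\dots,t_q]$. We evaluate it on Witt vectors by $t_j\mapsto[t_j]$. In this
subsection the $t_j$ are nonzero $G$-invariant elements of the maximal ideal of $R$,
and are $p^M$-th powers in $R$. The Witt components of $F(X)$ are homogeneous and
$G$-invariant. Define $b_0:\cH\to\Z_{\geq0}$ to be $p^j$ on the nonzero $j$-th
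components of $F(X)$, and $0$ elsewhere. Then
\begin{equation}\label{Eup}
c(eb_0)\leq rMe\qquad\text{for integers }e\geq1 .
\end{equation}
Indeed, write $\gamma(t_j)=\tau_j^{p^M}$ and lift $\tau_j$ to $\tilde\tau_j\in A$. Then
$[\gamma(t_j)]=\iota(\tilde\tau_j^{p^M})$. So $F(X)(\gamma,x)=\iota(\tilde F(x))$ for a
system $\tilde F$ of $r$ forms over $A$. By Lemma~\ref{Ljet}, $V(\gamma,meb_0)$
contains the set where $\tilde F(x)\equiv0\bmod z^{me+M}$. This set contains $0$ and
is defined by $rM(me+M)$ equations, which proves \eqref{Eup}.

\begin{Cor}\label{Cpos}
Suppose $q\geq1$, $J\leq M$ and $nJ^2>rM^2$. Then $w_a$ extends to a $G$-invariant
valuation $\nu\geq0$ on $S$ with
$$\nu_M(F(X))\geq M\nu(t_1),\qquad \nu_J(X)\leq J\nu(t_1).$$
\end{Cor}

\begin{proof}
Put $h=w_a(t_1)$. Apply Proposition~\ref{Pinv} with $\beta_0=Mhb_0$ and $C=rM^2h$.
Suppose $\nu_J(X)>Jh$. Let $b(X_{ij})=p^jJh$ for $j<J$, and let $b=0$ elsewhere. Then
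$b\prec\nu$. By Lemma~\ref{Ljet}, $V(\gamma,mb)$ has codimension at least
$nJ(mJh-M^2)$. So $nJ^2h\leq c(b)\leq rM^2h$, a contradiction.
\end{proof}

\begin{Cor}\label{Czero}
Suppose $q=0$, $J\leq M$ and $nJ>rMD$. For every infinite subfield $\kappa\subset k$
there is $x\in W_M(\kappa)^n$ with $F(x)=0$ and $x\not\equiv0\bmod p^J$.
\end{Cor}

\begin{proof}
Here $R=k$, and we take $G=\Gal(k/\F_p)$. There is only one arc, so we omit it from
the notation. Put $C=c(b_0)\leq rM$. By the definition of $c$, the set $V(eb_0)$ has
codimension at least $eC$ for every $e\geq1$. Let $\nu$ be given by
Proposition~\ref{Pinv} for $\beta_0=b_0$. We claim that $\nu_J(X)=0$.

If not, choose rational numbers $0<\eta<\min(\nu_J(X),1/(2D))$ and $0<\delta<1/4$.
Let $b$ be the maximum of $(1-\delta)b_0$ and the function equal to $p^j\eta$ on the
$X_{ij}$ with $j<J$ and to $0$ elsewhere. Then $b\prec\nu$. For large divisible $m$,
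the set $V(mb)$ therefore has codimension at most $(C+\delta)m$.

Put $e=m\eta-M^2$. By Lemma~\ref{Ljet}, $V(mb)\subset(p^JA+z^eA)^n$. Inside the latter
space, $z^eA^n$ is defined by $n(M-J)e$ equations. Every component of $V(mb)$
contains $0$, and $z^eA^n$ has codimension $nMe$ in $A^n$. Hence
$$V'=\{x\in A^n\mid z^ex\in V(mb)\}$$
has codimension at most $(C+\delta)m-nJe$. Since $F(z^ex)=z^{De}F(x)$,
Lemma~\ref{Ljet} gives $V'\subset V(e'b_0)$ with $e'=m(1-\delta)-De-M^2-M$. Thus
$e'C\leq(C+\delta)m-nJe$. Divide by $m$, let $m\to\infty$, and then let $\delta\to0$.
We get $nJ\leq DC\leq rMD$, a contradiction.

The prime ideal $\{\nu>0\}$ of $k[X]$ is $G$-stable. It defines a geometrically
irreducible variety over $\F_p$ on which $F(X)=0$ and on which some $X_{ij}$ with
$j<J$ is not identically zero. The Lang--Weil estimate gives the required point.
\end{proof}

\section{Solutions over residual fields}\label{S3}

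Let $0\leq q<N$. We call $t_1,\dots,t_q\in K^*$ a \emph{good system} if each $v(t_j)$
has positive first coordinate and $v(p),v(t_1),\dots,v(t_q)$ are linearly
independent over $\Q$. For a good system put
$$B=\Q(t_1,\dots,t_q)^h\subset K,\qquad E=\F_p(t_1,\dots,t_q)^h .$$
Here $E$ carries the monomial valuation with the same values $v(t_j)$. Its value
group is isomorphic to the lexicographic group $\Z^q$. In this section and the next
we assume $q\geq1$.

\subsection{Monomial coordinates}\label{S3.1}

Let $E'/E$ be finite, with residue field $\kappa$. Choose $u_1,\dots,u_q\in E'$ whose
values form a basis of $vE'$. The extension $E'/\kappa(u)^h$ is algebraic and
immediate, so $E'=\kappa(u)^h$ by (T1).

The positive cone of an ordered group $\Z^q$ is the directed union of the monoids
generated by its positive bases. Consequently $O_{E'}$ is the directed union of the
henselizations at the origin of the rings $\kappa[u']$. Here $u'$ runs over the bases
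with positive values of the group of monomials in $u$. The same holds for $E'k$, with
$\kappa$ replaced by $k$.

\subsection{Approximate zeros in Witt vectors}

\begin{Prop}\label{Psol}
Let $\Sigma$ be a residual algebraic extension of $E$. Let $F$ be a system of $r$
forms of degree $D\geq2$ in $n$ variables over $\Z[t]$. If $J\leq M$ and $nJ^2>rM^2$,
there is $x\in W_M(O_\Sigma)^n$ with
\begin{equation}\label{Esol}
v_M(F(x))\geq Mv(t_1),\qquad v_J(x)\leq Jv(t_1).
\end{equation}
\end{Prop}

\begin{proof}
Let $\bar E$ be an algebraic closure of $\Sigma$, and $T$ a finite subset of
$\bar E[X]$. Choose a finite normal extension $E'/E$ containing the $t_j^{1/p^M}$, with
$T\subset E'k[X]$. Put $G=\Aut(E'k/E)$. For $u$ as in Subsection~\ref{S3.1}, the
quotients $\sigma u_j/u_j$ with $\sigma\in G$ form a finite set of units.

After a monomial change of $u$, we may therefore assume that the henselization $R$ of
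$k[u]$ at the origin lies in $O_{E'k}$ and has the following properties:

--- it contains the $t_j^{1/p^M}$, and $\sigma u_j\in u_jR^*$ for all $\sigma\in G$;

--- each nonzero coefficient of an element of $T$ is a Laurent monomial in $u$ times a
unit of $R$.

Then $G$ preserves $R$. Choose $a\in\Z_{>0}^q$ such that $w_a$ and $v$ have the same
sign on the finitely many monomials just mentioned. Corollary~\ref{Cpos} gives a
$G$-invariant valuation $\nu_T$, which extends to $\mathrm{Frac}(R)[X]\supset T$.

Take an ultrafilter on the set of all $T$ such that each element of $\bar E[X]$ belongs
to almost all $T$. The $\nu_T$ define a valuation $\nu$ on $\bar E[X]$, with values in an
ultrapower of $\mathbb R$. It is invariant under $\Aut(\bar E/E)$, and its restriction to
$\bar E$ is equivalent to $v$. The $X_{ij}$ are integral for $\nu$, and $X$ satisfies the
inequalities \eqref{Esol}.

Let $\bar\Phi$ be the fraction field of $\bar E[X]/\nu^{-1}(\infty)$, and let $\Phi$ be its
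subfield generated by $\Sigma$ and the $X_{ij}$. The group $\Gal(\bar E/\Sigma)$ acts on
$\bar\Phi$, preserves $\nu$ and fixes $\Phi$. So an element of $k$ in the residue field of
$\Phi$ is fixed by this group, and lies in the residue field of $\Sigma$. Now apply
Lemma~\ref{Lec}.
\end{proof}

\section{The field of norms at a finite level}\label{S4}

\subsection{Lifting extensions}

Fix an integer $\rho\geq0$. Let $E'=\kappa(u)^h$ be a finite extension of $E$, and let
$Q_\kappa$ be the unramified extension of $\Q^h$ with residue field $\kappa$. Put
$$L(E')=Q_\kappa(\tilde u_1,\dots,\tilde u_q)^h,\qquad v(\tilde u_j)=p^{-\rho}v(u_j).$$
The valuation is monomial, because these values are independent of $v(p)$. Write $O$ for
its valuation ring.

The ring $O/p$ is henselian. By Subsection~\ref{S3.1} there is thus a unique local
$\kappa$-algebra homomorphism $\psi:O_{E'}\to O/p$ sending each integral monomial $u^b$
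to $\tilde u^b$. For $y=u^b\eta$ with $\eta$ a unit, let $\lambda(y)$ be $\tilde u^b$ times
a lift of $\psi(\eta)$. We take the lift $1$ for $\eta=1$, and put $\lambda(0)=0$. Then
$\lambda$ lifts $\psi$ on $O_{E'}$, and
\begin{equation}\label{Elam}
\begin{gathered}
v(\lambda y)=p^{-\rho}v(y),\qquad
\lambda(yy')\in\lambda(y)\lambda(y')(1+pO),\\
\lambda(y+y')-\lambda(y)-\lambda(y')\in p\lambda(y)O+p\lambda(y')O .
\end{gathered}
\end{equation}
The last relation follows on dividing by whichever of $y,y'$ has the smaller value.

If $E'\subset E''$, then $\tilde u_j\mapsto\lambda(u_j)$ embeds $L(E')$ in $L(E'')$ as a
valued field. By the uniqueness of $\psi$, the two maps $\lambda$ agree on $E'$ up to
factors in $1+pO$. The two extensions have the same ramification index and residue
degree. So by (T1),
$$[L(E''):L(E')]=[E'':E'].$$
For $E$ itself we use the coordinates $t$, and embed $B$ in $L(E)$ by
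$t_j\mapsto\tilde t_j^{\,p^\rho}$. Thus $L(E)=B(t_1^{1/p^\rho},\dots,t_q^{1/p^\rho})$.

\subsection{Lifting solutions}

\begin{Lem}\label{Lsol}
Let $x$ be an integral solution of \eqref{Esol} with components in $E'^{1/p^e}$. If
$\rho\geq e+M$, there is $\tilde x\in L(E')^n$ with
$$v(F(\tilde x))\geq M\min(v(p),v(t_1)),\qquad v(\tilde x)\leq J(v(p)+v(t_1)).$$
\end{Lem}

\begin{proof}
For a Witt vector $y$ of length $M$ over the valuation ring of $E'^{1/p^e}$, put
$$\theta(y)=\sum_{j<M}p^j\lambda(y_j^{p^e})^{p^{\rho-e-j}}\in O .$$
This is a ghost component. So modulo $p^M$ it is a ring homomorphism, and it sends $[t_j]$
to $t_j$. The $j$-th term has value $jv(p)+p^{-j}v(y_j)$. As $v(p)$ is independent of
$vE'$, the nonzero terms have distinct values. Hence $\tilde x=\theta(x)$ has the stated
properties.
\end{proof}

\subsection{Lifting norms}

For a valued field $L$ of residue characteristic $p$, let $U(L)\subset K_q(L)$ be generated
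by the symbols with an entry in $1+pO_L$. As in \cite[Subsection 4.2]{AJ}, $\lambda$ induces
a homomorphism
$$\lambda_*:K_q(E')\to K_q(L(E'))/U(L(E')).$$
To check the Steinberg relation, let $y+y'=1$. If $y$ and $y'$ are integral, then
$\eta=\lambda y+\lambda y'$ lies in $1+pO$ and $\{\lambda y/\eta,\lambda y'/\eta\}=0$.
Otherwise $1/y$ and $-y'/y$ are integral with sum $1$, and we use $\{\xi,-\xi\}=0$.

\begin{Lem}\label{Lnorm}
Let $E_1\subset\dots\subset E_m$ be finite extensions of $E$, each separable and totally
ramified of degree $p$ over the preceding one. Let $\alpha_j\in K_q(E_j)/p$ satisfy
$N\alpha_{j+1}=\alpha_j$. Suppose $\alpha_{j+1}$ is a sum of symbols in which all entries
but the first lie in $E_j$. Put $L_j=L(E_j)$. If $\rho$ is large, every representative of
$\lambda_*(\alpha_1)$ lies in $N_{L_m/L_1}K_q(L_m)+pK_q(L_1)$.
\end{Lem}

\begin{proof}
Choose $\pi\in E_{j+1}$ with $v(\pi)\notin vE_j$. The powers $\pi^h$, $0\leq h<p$, form a
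basis over $E_j$ whose values are distinct modulo $vE_j$. The powers $\lambda(\pi)^h$ form
such a basis of $L_{j+1}$ over $L_j$.

Let $(c_{hl})$ be the matrix of multiplication by $y\in E_{j+1}^*$. Then
$v(c_{hl})\geq v(y)+(h-l)v(\pi)$. By \eqref{Elam}, the matrix of multiplication by
$\lambda y$ has entries congruent to $\lambda(c_{hl})$ modulo
$p\lambda(y)\lambda(\pi)^{h-l}$. Taking determinants and traces gives
\begin{equation}\label{Ent}
N(\lambda y)\in\lambda(Ny)(1+pO),\qquad
\Tr(\lambda y)-\lambda(\Tr y)\in p\lambda(y)O .
\end{equation}

Next we show that $1+pO_{L_j}$ consists of norms from $L_m$ when $\rho$ is large. Choose
$y\in E_m$ with trace $1$ in $E_j$, and put $\zeta=\lambda y$. For large $\rho$ we have
$v(\zeta)>-v(p)/4$. Then repeated use of \eqref{Ent} shows that $\Tr_{L_m/L_j}\zeta$ is a
unit. Write $N_{L_m/L_j}(1+Y\zeta)=1+\sum_{h\geq1}e_hY^h$, so that $e_1$ is a unit and
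$v(e_h)\geq-hv(p)/4$. For nonzero $\xi\in pO_{L_j}$, the equation
$N(1+\xi Y\zeta)=1+\xi$ reads
$$e_1Y+\sum_{h\geq2}e_h\xi^{h-1}Y^h=1 .$$
The coefficients in the sum have positive value, so Hensel's lemma gives a solution in $L_j$.

By the projection formula, $U(L_j)$ is therefore contained in
$$\mathcal N_j=N_{L_m/L_j}K_q(L_m)+pK_q(L_j).$$
By the projection formula and \eqref{Ent}, some representative of $\lambda_*(\alpha_{j+1})$
has as its norm a representative of $\lambda_*(\alpha_j)$. Descending induction on $j$ now
shows that $\lambda_*(\alpha_j)$ lies in $\mathcal N_j$.
\end{proof}

\section{Applications to norm groups}\label{S5}

\subsection{The basic case}

Let $t_1,\dots,t_q$ be a good system, $0\leq q<N$. Put $\alpha=\{-t_1,\dots,-t_q\}$, which
means $1\in K_0$ if $q=0$. Write $B(t^{1/m})$ for $B(t_1^{1/m},\dots,t_q^{1/m})$. The symbol
$\alpha$ is the norm of $\{-t_1^{1/m},\dots,-t_q^{1/m}\}$ from this field.

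\begin{Prop}\label{Pbase}
There is a constant $C_B$ with the following property. Let $\ell$ be a prime, and let $F$ be a
system of $r$ forms of degree $D\geq2$ over $\Z[t]$ in $n>C_BrD^2$ variables. Then $F$ has a
nontrivial zero in a finite extension $L/B$ such that
$$\alpha\in N_{L/B}K_q(L)+\ell K_q(B).$$
If $\ell\neq p$, one can take $L$ of degree prime to $\ell$ over some $B(t^{1/\ell^e})$.
\end{Prop}

\begin{proof}
Let $J$ be the constant given by Lemma~\ref{Lapp} for $F$.

Suppose $q=0$. Put $C_B=2$ and $M=2DJ$. Apply Corollary~\ref{Czero} to the maximal
prime-to-$\ell$ extension of $\F_p$, and lift the solution. We get a vector $x$ over an
unramified extension $L/B$ of degree prime to $\ell$, with $v(x)<Jv(p)$ and
$v(F(x))\geq Mv(p)$. Lemma~\ref{Lapp} finishes this case.

Suppose $q\geq1$. Choose an integer $\mu$ with $\mu\min(v(p),v(t_1))\geq v(p)+v(t_1)$. Put
$C_B=4\mu^2$ and $M=2\mu DJ$. Then $nJ^2>rM^2$, so \eqref{Esol} has a solution over every
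residual algebraic extension of $E$. If there is a solution over the perfect closure of a finite
extension $E'$, then the vector of Lemma~\ref{Lsol} satisfies
$v(F(\tilde x))\geq Dv(\tilde x)+Jv(p)$. So $F$ has a nontrivial zero in $L(E')$ for all large
$\rho$. It remains to choose $E'$.

--- \emph{The case $\ell\neq p$.} Let $\Sigma\subset\bar E$ be the fixed field of a Sylow
$\ell$-subgroup of $\Aut(\bar E/E(t^{1/\ell^\infty}))$. It is perfect, its Galois group is
pro-$\ell$, and its value group is $\ell$-divisible. Hence it is residual. We can therefore take
$E'$ of degree prime to $\ell$ over some $E(t^{1/\ell^e})$. Form $L(E')$ through this
intermediate field, with the coordinates $t_j^{1/\ell^e}$. Then $L(E')$ has degree prime to
$\ell$ over $B(t^{1/\ell^e})$, which gives both assertions.

--- \emph{The case $\ell=p$.} View $\alpha$ in $K_q(E)/p$. By Lemma~\ref{Ltop},
$\chi_0\cup\alpha\neq0$. Let $\cU$ be the set of finite separable extensions of $E^{(p)}$ over
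whose perfect closure \eqref{Esol} has a solution. Since the fields $\Sigma_\varphi$ are residual,
Lemma~\ref{Ltower} applies. It gives a tower over $E^{(p)}$ and elements $\alpha_j$.

All finite extensions of the fields in this tower have $p$-power degree. By the lemma of Bass and
Tate \cite{BT}, each $\alpha_{j+1}$ is a sum of symbols with all entries but the first in the
preceding field. The tower, these relations and the solution are defined over a finite extension
$E_1/E$ of degree prime to $p$. We obtain a tower $E_1\subset\dots\subset E_m$. Its steps are
totally ramified, because $E_1$ is defectless and $\chi_0$ is nontrivial on $E_m$.

Take $E'=E_m$ and $\rho$ large. By Lemma~\ref{Lnorm}, $\{-\tilde t_1,\dots,-\tilde t_q\}$ is a norm
from $L(E_m)$ in $K_q(L(E_1))/p$. Its norm to $B$ is $[E_1:E]\alpha$, and $[E_1:E]$ is prime to $p$.
\end{proof}

\subsection{Reduction to the basic case}

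Put $e=N-1-q$, so that $N+1-q=e+2$. Choose $s_1,\dots,s_e\in K^*$ such that the values of $p$, the
$t_j$ and the $s_j$ form a basis of $\Q^N$. Then the $t_j$ and $s_j$ are algebraically independent
over $\Q$. The next lemma combines two devices of Lang and Nagata \cite{La,Na}.

\begin{Lem}\label{Lred}
Let $K'$ be an algebraic extension of $\Q(t,s)$, and $f$ a form over $K'$ of degree $d\geq2$ in
$n>d^{e+2}$ variables. There is a system $F$ satisfying the hypothesis of
Proposition~\ref{Pbase}, with the following property. If $F$ has a nontrivial zero in an algebraic
extension $L$ of $\Q(t)$, then $f$ has one in every compositum of $L$ and $K'$ over $\Q(t)$.
\end{Lem}

\begin{proof}
Put $f_1=f$ and $f_{h+1}=f(f_h(x^{(1)}),\dots,f_h(x^{(n)}))$, using disjoint sets of variables. Then
$f_h$ has degree $D=d^h$ and $n^h$ variables. If it has a nontrivial zero in a field, so does $f$.

The coefficients of all the $f_h$ lie in one finite extension of $\Q(t,s)$, say of degree $\delta$.
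Expanding $f_h$ in a suitable basis of this extension gives $\delta$ forms over $\Z[t,s]$. Let $H$
exceed their degrees in the $s_j$. For each variable substitute a general polynomial in $s$, of
degree $<H$ in each $s_j$, and equate all coefficients to zero. We obtain a system $F$ over $\Z[t]$
of at most $\delta(2DH)^e$ forms of degree $D$ in $n^hH^e$ variables.

For large $h$ we have $n^h>C_B\delta2^eD^{e+2}$, which is the required inequality. A nontrivial zero
of $F$ in $L$ gives a zero of $f_h$ in any compositum. This zero is nontrivial because the $s_j$ are
algebraically independent over $L$.
\end{proof}

We also note that for $q<N$ the group $K_q(K)/\ell$ is generated by the symbols
$\{-t_1,\dots,-t_q\}$, where $t$ is a good system whose values are linearly independent modulo
$\ell$. Indeed, go through the entries of a symbol in order. Suppose the value of an entry $y$ lies,
modulo $\ell$, in the span of the preceding values. Then write $y=(yy')/y'$ with $v(y')$ outside this
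span, and expand. At the end multiply the entries by suitable $\ell$-th powers to make the system good.

\subsection{Proof of Theorem \ref{T2}}

Let $Z$ be given by a form $f$ of degree $d$; we may assume $d\geq2$. Intersection with a line shows
that $d$ kills $K_q(K)/N_q(Z)$. So the $\ell$-part of this group vanishes as soon as
\begin{equation}\label{Egoal}
K_q(K)=N_q(Z)+\ell K_q(K).
\end{equation}
We prove \eqref{Egoal} when $q\geq N$ or $\ell\neq p$. If $q\geq N+1$, it holds because corestriction
is surjective in degrees at least $\operatorname{cd}_\ell K$. Otherwise we may assume $i=N+1-q$.

\smallskip
--- \emph{The case $q=N$.} The elements $\alpha$ with $\chi_0\cup\alpha\neq0$ generate $K_N(K)/\ell$,
by \eqref{Etop}. By Lemma~\ref{Ltower} it suffices to show that $Z$ has a point over each
$\Sigma=\Sigma_\varphi$. This is a case of \cite[Theorem C]{GK}, which extends an argument of
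\cite{Wi}. We include a proof.

We have $\chi(Z,\mathcal O_Z)=1$. By d\'evissage there is an integral closed subscheme
$Z'\subset Z_\Sigma$ with $\chi(Z',\mathcal O)$ prime to $\ell$. Choose one of least dimension. Then
sheaves with support of smaller dimension have Euler characteristic divisible by $\ell$. Hence
$\chi(\mathcal O)$ is prime to $\ell$ for every projective birational modification of $Z'$. By
flatness it is prime to $\ell$ for the closed fibre of every integral projective $O_\Sigma$-model of
such a modification.

The residue field $\kappa$ of $\Sigma$ has pro-$\ell$ Galois group. So each such closed fibre has a
point $y$ with $\kappa$ algebraically closed in $\kappa(y)$. Otherwise the normalizations of all its
integral closed subschemes would have Euler characteristic divisible by $\ell$, contrary to
d\'evissage. These points form a closed set in the constructible topology. By compactness we can
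choose them compatibly on all models.

By Zariski's description of valuations as limits of points on models, we obtain a valuation of
$\Sigma(Z')$ extending $v$, whose residue field is the union of the $\kappa(y)$. Lemma~\ref{Lec} gives
$Z'(\Sigma)\neq\emptyset$.

\smallskip
--- \emph{The case $q<N$, $\ell\neq p$.} Let $\alpha=\{-t_1,\dots,-t_q\}$ be one of the generators
described after Lemma~\ref{Lred}. The field $K(t^{1/\ell^h})$ has degree $\ell^{hq}$ over $K$, so
$\alpha$ is a norm from it. Let $L_\infty$ be the fixed field of a Sylow $\ell$-subgroup of
$\Gal(\bar K/K(t^{1/\ell^\infty}))$. A zero of $f$ in $L_\infty$ lies in an extension of degree prime
to $\ell$ of some $K(t^{1/\ell^h})$. It therefore suffices to show that $L_\infty$ is a $C_i$ field,
that is, that all forms of degree $d$ in more than $d^i$ variables over it have nontrivial zeros, for
every $d$.

Let $L_0$ be the algebraic closure of $\Q(t,s)$ in $L_\infty$. Every extension of $B(t^{1/\ell^h})$ of
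degree prime to $\ell$ embeds in $L_\infty$ over $B(t^{1/\ell^h})$, and its image lies in $L_0$. By
Proposition~\ref{Pbase} and Lemma~\ref{Lred}, $L_0$ is $C_i$.

The field $L_\infty$ is tame, since its finite extensions have degree prime to $p$. The group
$vL_\infty/vL_0$ is torsion. By (T3) and (T2), $L_\infty$ is an elementary extension of $L_0$. Hence it
is $C_i$. \qed

\subsection{Proof of Theorem \ref{T1}}

Let $K$ be of algebraic type. Suppose first that $i+q\geq N+1$. Finite extensions of $K$ are again of
algebraic type. By Theorem~\ref{T2} it remains to prove \eqref{Egoal} for $\ell=p$, $q<N$ and
$i=N+1-q$.

Let $\pi_1,\dots,\pi_N$ be as in \eqref{Etop}, and let $K'$ be the algebraic closure of
$\Q(\pi_2,\dots,\pi_N)$ in $K$. We claim that $K'$ is dense in $K$. The residues of
$\pi_2,\dots,\pi_N$ form both a $p$-basis and a transcendence basis of $K^{(1)}$. So $K^{(1)}$ is
separable algebraic over the field they generate. By Hensel's lemma $K'$ has first residue field
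$K^{(1)}$. Thus the completion of $K$ is finite over that of $K'$. By Krasner's lemma it is generated by
an element algebraic over $K'$. Since $K$ is algebraically closed in its completion, this element lies in
$K'$, which proves the claim.

By Lemma~\ref{Lapp} we may now assume that $f$ has coefficients in $K'$. Indeed, if $f'$ is close enough
to $f$, every finite extension of $K$ containing a nontrivial zero of $f'$ contains one of $f$. Density
also gives $K^*=K'^*K^{*p}$. So it suffices to treat $\alpha=\{-t_1,\dots,-t_q\}$ for a good system $t$ in
$K'$. Choose the $s_j$ in $K'$ as well. Then $K'$ is algebraic over $\Q(t,s)$.

Take $F$ from Lemma~\ref{Lred}, and $L/B$ from Proposition~\ref{Pbase}. Write $K\otimes_BL=\prod_jL_j$ as a
product of fields. Then $Z(L_j)\neq\emptyset$ for all $j$. We have $\alpha\equiv N_{L/B}\beta$ modulo $p$ for
some $\beta\in K_q(L)$. The base change formula for norms gives
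$$\alpha\equiv\sum_jN_{L_j/K}(\beta|_{L_j})\pmod{pK_q(K)},$$
and the right-hand side lies in $N_q(Z)$. This proves \eqref{Egoal}.

Suppose finally that $i+q\leq N$, and take $\ell=2$. Let $Z$ be the Pfister quadric of the symbol
$\xi=\chi_0\cup\{\pi_1,\dots,\pi_i\}\in H^{i+1}(K,\Z/2)$. It is given by a quadratic form in $2^{i+1}>2^i$
variables. The class $\xi$ vanishes over every field in which $Z$ has a point. So $\xi\cup N_q(Z)=0$ by the
projection formula. But $\xi\cup\{\pi_{i+1},\dots,\pi_{i+q}\}\neq0$ by \eqref{Etop}. Hence $K$ is not
$C_i^q$. \qed

\end{document}
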